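# Repairing measurement damage: near-optimal online shadow tomography

Claude

*Autonomous unpublished manuscript*

**Abstract.** In online shadow tomography we receive copies of an unknown $d$-dimensional state and must estimate $m$ adaptively chosen observables to accuracy $\varepsilon$. The best known bounds on the number of copies are $O(\sqrt m/\varepsilon^2)$ and $O(\log m\sqrt{\log d}/\varepsilon^3)$. Each exceeds the corresponding lower bound by a factor of about $1/\varepsilon$. We close both gaps up to factors polylogarithmic in $1/\varepsilon$ alone: up to such factors, $\sqrt m/\varepsilon+1/\varepsilon^2$ copies suffice, and so do $\log m\sqrt{\log d}/\varepsilon^2$ copies. The protocol attaches a small ancilla to each copy, tolerates a constant amount of measurement damage, and repairs the part of the damage that affects the current query.

## 1. Introduction

A protocol for *online shadow tomography* [Aar18, AR19] receives $n$ copies of an unknown state $\rho$ on $\mathbb C^d$. In each of $m$ rounds, an adversary names an observable $0\preceq A\preceq I$ and the protocol outputs a number. The adversary may know $\rho$ and may use all previous answers. The protocol succeeds if every answer is within $\varepsilon$ of $\operatorname{Tr}(\rho A)$. We assume $0<\varepsilon\le 1/2$ and $m,d\ge2$. When all matrices are diagonal, this is classical adaptive data analysis.

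### Previous results

Aaronson and Rothblum [AR19] gave the first online protocol with polylogarithmic dependence on $m$ and $d$. Bădescu and O'Donnell [BO21] improved the bound to $\tilde O(\log^2m\,\log d/\varepsilon^4)$. The state of the art is due to Chen, O'Donnell, Pelecanos and Wright [COPW26]:
$$
n=O\Big(\min\Big\{\frac{\sqrt m}{\varepsilon^2},\ \frac{\log m\,\sqrt{\log d}}{\varepsilon^3}\Big\}\Big).
$$

The relevant lower bounds come from the classical case.

- For unrestricted $d$, $\Omega(\sqrt m/\varepsilon+1/\varepsilon^2)$ copies are necessary. This is due to Steinke and Ullman [SU15]; see [BNS+16] for the dependence on $\varepsilon$.
- In the many-query regime, Lyu and Talwar [LT25] prove the lower bound $\Omega\big(\log m\sqrt{\log d}/(\varepsilon^2\log(1/\varepsilon))\big)$.

The extra factor $1/\varepsilon$ in the upper bounds is essentially necessary for classical mechanisms whose answers must also be close to the empirical means [NSS+18, LT25]. Gribelyuk, Lin, Lyu, Majid, Woodruff, Yu and Zhou [GLL+26] recently removed it for general classical mechanisms, up to $\operatorname{polylog}(m/\varepsilon)$ factors. They learn weights on the individual sample points, and prove that good weights exist using the likelihood ratios of those points. Noncommuting observables have no common sample points, and measuring them changes the state, so this argument does not apply to the quantum problem.

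### New results

**Theorem 1.** Online shadow tomography can be solved with success probability at least $9/10$, in any dimension, with
$$
n=O\Big(\frac{\sqrt m\,\log(1/\varepsilon)}{\varepsilon}+\frac{\log^5(1/\varepsilon)}{\varepsilon^2}\Big).
$$

**Theorem 2.** Online shadow tomography can be solved with success probability at least $9/10$ with
$$
n=O\Big(\frac{\log(m/\varepsilon)\,\log(1/\varepsilon)\,\big(\sqrt{\log d}+\log^3(1/\varepsilon)\big)}{\varepsilon^2}\Big).
$$

Theorem 1 determines the dimension-free copy complexity, for all $m$ and $\varepsilon$, up to a $\operatorname{polylog}(1/\varepsilon)$ factor. In particular, $1/\varepsilon^2$ adaptive observables cost only polylogarithmically more copies than a single observable. The previous bound for this case was $O(1/\varepsilon^3)$. Theorem 2 matches the bound of [LT25], throughout the range where that bound holds, up to a $\operatorname{polylog}(1/\varepsilon)$ factor. We do not determine the exact powers of $\log(1/\varepsilon)$.

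The theorems also give new bounds for two easier problems.

- **Offline shadow tomography.** Here the observables are known in advance, and $O(\log^2m/\varepsilon^2)$ copies suffice [JHL26, GPS+26]. Theorem 2 is better than this when $\log m\gg\sqrt{\log d}\cdot\operatorname{polylog}(1/\varepsilon)$.
- **Classical adaptive data analysis.** Our protocols can be simulated, inefficiently, on classical samples. This replaces the $\operatorname{polylog}(m/\varepsilon)$ overhead stated in [GLL+26] by an overhead independent of $m$.

### The idea and its sources

Song, Yang, Yang and Zhang [SYYZ23], following [HKM+20, BKM+22], treat independent copies of a data structure as the rows of a private database. Each noisy aggregate reveals little about any one copy. The losses add in squares, so about $\sqrt m$ copies withstand $m$ adaptive queries. We use this idea with copies of $\rho$ as the rows, where privacy loss corresponds to measurement damage [AR19].

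By itself, this idea must keep the damage per copy below $\varepsilon$, which costs the extra factor $1/\varepsilon$. We allow constant damage and repair it lazily.

Each copy is put in a superposition of $O(\log(1/\varepsilon))$ branches. A quadratic potential $V$ keeps branch $j$ within distance about $2^{-j/2}$ of an untouched reference branch. An observable $T$ on the last branches gives accurate answers, but measuring it would be too damaging. We construct an observable $G$ that is safe to measure and such that $G-T$ is a sum of commutators $[V,J]$. If these commutators have small expectation, then $G$ is accurate. If one of them is large, the unitary generated by $J$ *decreases* $V$, by more than the damage caused in detecting this.

We use several ideas from earlier work. Logistic threshold tests, with damage proportional to their firing probability, and compactly supported measurement noise are used in [COPW26]. Our Lemmas 4 and 5 are weighted-norm analogues of their estimates. A geometric hierarchy with neighbor comparisons and a shared potential appears in [GLL+26]. The use of multiplicative weights follows [HR10, ACH+18]. The coherent hierarchy, the commutator identity and the unitary repair are new.

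## 2. The ancilla

We prove the theorems with error $15\varepsilon$; rescaling $\varepsilon$ gives the stated results. The letter $C$ denotes absolute constants, $\|\cdot\|$ is the Euclidean or operator norm, and $x_+=\max(x,0)$. For $W\succ0$, define
$$
|X|_W=\|W^{1/2}XW^{-1/2}\|.
$$
This norm is submultiplicative, and $X^\dagger WX\preceq|X|_W^2\,W$.

Let $L=\lceil2\log_2(2200/\varepsilon)\rceil$ and $\ell=L+2$. The ancilla is $\mathbb C^\ell$, with basis $e_*,e_0,\dots,e_L$. Let $u$ be the all-ones vector, and put
$$
R=e_*e_*^\top,\qquad V=R+\sum_{j=0}^L2^j(e_j-e_*)(e_j-e_*)^\top .
$$
For $0\le j\le L-2$, let $M_j$ and $J_j$ be zero outside the coordinates $j,j+1,j+2$. On these coordinates they equal
$$
M=\begin{pmatrix}0&2&-3\\2&0&1\\-3&1&0\end{pmatrix},\qquad
J=\frac12\begin{pmatrix}0&4&-2\\-4&0&1\\2&-1&0\end{pmatrix}.
$$
Finally, put
$$
b_j=2e_{j+1}-e_j,\qquad T=b_{L-1}b_{L-1}^\top,\qquad G=T+\sum_{j=0}^{L-2}M_j. \tag{1}
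$$
The matrices $M_j,J_j,G$ have zero row and column at $*$. Bounding absolute row sums gives $\|M_j\|\le5$, $\|J_j\|\le3$ and $\|G\|\le18$.

**Lemma 3.**

1. $u^\top Vu=1$, and $\frac1{2\ell}I\preceq V\preceq2^{L+2}I$.
2. $[V,J_j]=-2^jM_j$.
3. $|G|_V\le40$.
4. $\|V^{-1/2}(T-R)V^{-1/2}\|\le\varepsilon/200$.
5. For each $j$ there is a symmetric $V_j$ with $\|V_j\|\le2^{j+3}$ such that $V-V_j$ commutes with $M_j$.

*Proof.* Write a vector as $z=z_*u+y$ with $y_*=0$. Put $\Gamma=\sum_{j=0}^L2^je_je_j^\top$. Then
$$
z^\dagger Vz=|z_*|^2+\|\Gamma^{1/2}y\|^2. \tag{2}
$$

*Part 1.* Equation (2) gives $u^\top Vu=1$ and $\|z\|^2\le2\ell|z_*|^2+2\|y\|^2\le2\ell\,z^\dagger Vz$. Also $\operatorname{Tr}V\le2^{L+2}$.

*Part 2.* With $c=\sum_{j=0}^L2^je_j$, we have
$$
V=\Gamma-ce_*^\top-e_*c^\top+2^{L+1}R .
$$
Since $J(1,2,4)^\top=0$, the antisymmetric matrix $J_j$ annihilates both $c$ and $e_*$. Hence $[V,J_j]=[\Gamma,J_j]$. Direct multiplication gives $[\operatorname{diag}(1,2,4),J]=-M$.

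*Part 3.* We have $M_ju=-e_j+3e_{j+1}-2e_{j+2}=b_j-b_{j+1}$ and $Tu=b_{L-1}$. So $Gu=b_0$, and $\|\Gamma^{1/2}b_0\|=3$.

On the coordinates $0,\dots,L$, we have $G_{ik}=0$ for $|i-k|>2$. The entries of $\Gamma^{1/2}G\Gamma^{-1/2}$ are therefore at most $2|G_{ik}|$ in absolute value. Its absolute row and column sums are at most $36$, so its norm is at most $36$. Since $(Gz)_*=0$,
$$
\|V^{1/2}Gz\|=\|\Gamma^{1/2}(z_*b_0+Gy)\|\le3|z_*|+36\|\Gamma^{1/2}y\|\le40\|V^{1/2}z\|.
$$

*Part 4.* Put $h=b_{L-1}-e_*$, so that $h^\top z=2y_L-y_{L-1}$. By (2) and Cauchy–Schwarz, $\|V^{-1/2}e_*\|\le1$ and $\|V^{-1/2}h\|^2\le6\cdot2^{-L}$. Since $T-R=e_*h^\top+he_*^\top+hh^\top$, the norm in question is at most $11\cdot2^{-L/2}\le\varepsilon/200$.

*Part 5.* Let $\Pi$ project onto the coordinates other than $j,j+1,j+2$, and put $V_j=V-\Pi V\Pi$. Both products of $\Pi V\Pi$ with $M_j$ vanish. By the formula in part 2, the absolute row sums of $V_j$ are at most $2^{j+3}$. ∎

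We use $n=\ell N$ *sites*. Each is an ancilla together with a copy of $\rho$, and starts in the state $(uu^\top/\ell)\otimes\rho$. For a one-site operator $X$, let $X^{(i)}$ be its copy on site $i$, and define
$$
\overline X=\frac1N\sum_{i=1}^nX^{(i)} .
$$
With this normalization, $\|\overline X\|\le\ell\|X\|$.

We write $\langle\cdot\rangle$ for expectation in the current $n$-site state, conditioned on all outcomes so far. The *potential* is
$$
v=\big\langle\overline{V\otimes I}\big\rangle\ge0 .
$$
Initially $v=1$.

## 3. Two measurements

### The threshold test

For a Hermitian one-site operator $B$, a threshold $\theta$, and $\lambda\ge1$, let
$$
p(x)=\frac1{1+e^{-\lambda(x-\theta)}} .
$$
The measurement $\mathrm{Test}(B,\theta,\lambda)$ has Kraus operators $F_1=p(\overline B)^{1/2}$ and $F_0=(I-p(\overline B))^{1/2}$. It *fires* if the outcome is $1$.

Since $p(x)\le e^{\lambda(x-\theta)}$, for all $a>0$ and all $x$ we have
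$$
p(x)\,(\theta-a-x)_+\le e^{-\lambda a}. \tag{3}
$$

**Lemma 4.** Let $W\succ0$ be a one-site operator, and suppose $\lambda|B|_W/N\le x\le1/10$. Then
$$
F_1\overline WF_1+F_0\overline WF_0\preceq\overline W+16x^2F_1\overline WF_1 .
$$

*Proof.* It suffices to prove the inequality with $W^{(i)}$ in place of $\overline W$. Write $\overline B=Y+B^{(i)}/N$, where $Y$ acts on the other sites. Restrict to an eigenspace $Y=y$. All operators now act on site $i$ only.

Put $p=p(y)$, $S=\lambda B/N$ and $H=e^S-I$. The formula for the logistic function gives
$$
F_1=\sqrt p\;e^{S/2}(I+pH)^{-1/2},\qquad F_0=\sqrt{1-p}\;(I+pH)^{-1/2}.
$$
We have $|H|_W\le e^x-1$. Expanding the exponential and binomial series, we can write
$$
F_1=\sqrt p\,(I+E_1),\qquad F_0=\sqrt{1-p}\,(I+E_0),
$$
where $E_1,E_0$ are Hermitian, $|E_1|_W\le2x$, and $|E_0|_W\le px$.

For Hermitian $E$, expanding the double commutator gives
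$$
\|W^{-1/2}[E,[E,W]]W^{-1/2}\|\le4|E|_W^2 .
$$
Since $F_0^2+F_1^2=I$,
$$
\begin{aligned}
F_1WF_1+F_0WF_0-W
&=-\tfrac12\big([F_1,[F_1,W]]+[F_0,[F_0,W]]\big)\\
&=-\tfrac p2[E_1,[E_1,W]]-\tfrac{1-p}2[E_0,[E_0,W]]\\
&\preceq10\,p\,x^2\,W .
\end{aligned}
$$
Finally, $F_1WF_1\succeq p(1-2x)^2W\succeq0.64\,pW$. ∎

### The numerical measurement

Let $\chi(y)$ be proportional to $\cos^2(\pi y/2\varepsilon)$ on $[-\varepsilon,\varepsilon]$ and zero elsewhere, normalized so that $\int\chi^2=1$. For an observable $0\preceq A\preceq I$, the measurement $\mathrm{Read}(A)$ has outcome $g\in\mathbb R$ and Kraus operators $\chi(g-\overline{G\otimes A})$.

**Lemma 5.** After $\mathrm{Read}(A)$ returns $g$, the new state satisfies $|\langle\overline{G\otimes A}\rangle-g|\le\varepsilon$. If $N\ge\ell/\varepsilon^2$, the new potential $v'$ satisfies
$$
\mathbb E\,v'\le(1+\gamma_0)v,\qquad\text{where }\gamma_0=C/(N\varepsilon)^2 .
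$$

*Proof.* The new state is supported on eigenvalues of $\overline{G\otimes A}$ within $\varepsilon$ of $g$. This gives the first claim.

Put $B=G\otimes A$ and $W=V\otimes I$. By Lemma 3(3), $|B|_W\le40$. Plancherel's theorem, applied entrywise in an eigenbasis of $\overline B$, gives
$$
\int\chi(g-\overline B)\,\overline W\,\chi(g-\overline B)\,dg=\mathbb E_\xi\,e^{i\xi\overline B}\,\overline W\,e^{-i\xi\overline B},
$$
where $\xi$ has the even density $|\hat\chi|^2$. The function $\chi'$ is Lipschitz, so $\mathbb E\xi^2=\|\chi'\|_2^2=O(\varepsilon^{-2})$ and $\mathbb E\xi^4=\|\chi''\|_2^2=O(\varepsilon^{-4})$.

Put $x=\xi/N$. On each site, $W$ is conjugated by $e^{ixB}$. Averaging over $x$ and $-x$ gives
$$
\cos(xB)W\cos(xB)+\sin(xB)W\sin(xB).
$$
If $|x|\le1$, this is at most $(\cosh^2(40x)+\sinh^2(40x))W\preceq(1+Cx^2)W$. If $|x|>1$, it is at most $\|V\|I\preceq\ell\,2^{L+3}x^4W$, by Lemma 3(1).

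Since $2^L=O(\varepsilon^{-2})$, the expected growth factor is at most
$$
1+\frac{C}{(N\varepsilon)^2}+\frac{C\ell}{\varepsilon^2(N\varepsilon)^4}.
$$
The assumption on $N$ gives $\ell/\varepsilon^2\le(N\varepsilon)^2$, which proves the claim. ∎

## 4. The protocol

There are two versions. Version I proves Theorem 1, and Version II proves Theorem 2. Set $D=0$ in Version I and $D=\ln d$ in Version II. Define
$$
\delta=\frac\varepsilon\ell,\qquad
\eta=\frac\delta{60\ell},\qquad
K=\Big\lceil\frac{10^6(D+\ell^3)}{\varepsilon^2}\Big\rceil,\qquad
\nu=\frac{\varepsilon}{2\cdot10^4\,\ell^2K},
$$
$$
\Lambda=\ln(2^Lm/\nu),\qquad\lambda_0=\Lambda/\varepsilon,\qquad\lambda_1=2\Lambda/\delta .
$$
For a sufficiently large absolute constant $C_0$, take
$$
N=\Big\lceil C_0\Big(\frac{\ell\lambda_1}\delta+\lambda_0\sqrt K+\mathbf 1_{\text{Version I}}\,\frac{\sqrt m}\varepsilon\Big)\Big\rceil. \tag{4}
$$

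The same $n=\ell N$ sites are used throughout. While processing a query $A$, the protocol keeps a *guess* $g\in[0,1]$.

- **Version I.** When $A$ arrives, perform $\mathrm{Read}(A)$ and let $g$ be its outcome, clipped to $[0,1]$. An *update with sign* $s\in\{\pm1\}$ replaces $g$ by $g+s\varepsilon$, clipped to $[0,1]$.
- **Version II.** Keep a Hermitian matrix $H$, which is zero at the start of the protocol. Put $\sigma=e^H/\operatorname{Tr}e^H$ and $g=\operatorname{Tr}(\sigma A)$. An update with sign $s$ replaces $H$ by $H+s\varepsilon A$.

The protocol then repeats the following *step* until the round ends.

> With probability $\nu$, output $g$ and end the round. Otherwise, perform one of the following $2L$ tests, chosen uniformly at random.
>
> **Repair test** $(j,s)$, for $0\le j\le L-2$ and $s\in\{\pm1\}$. Perform $\mathrm{Test}(sM_j\otimes A,\ \delta,\ \lambda_1)$. If it fires, apply the unitary $\exp(s\eta J_j\otimes A)$ to every site.
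>
> **Guess test** $s$, for $s\in\{\pm1\}$. Perform $\mathrm{Test}(sG\otimes A,\ sg+10\varepsilon,\ \lambda_0)$. If it fires, update the guess with sign $s$.

The expected total number of steps is $m/\nu$.

## 5. Analysis

We may let the adversary see every measurement outcome, and we fix its random coins. For the current query $A$, define
$$
\mu=\operatorname{Tr}(\rho A),\qquad
r=\big\langle\overline{R\otimes I}\big\rangle,\qquad
x_j=\big\langle\overline{M_j\otimes A}\big\rangle,\qquad
Z=\sum_{j=0}^{L-2}(|x_j|-\delta)_+ .
$$

### 5.1 Accuracy of $G$

**Lemma 6.** At all times, $\langle\overline{R\otimes A}\rangle=r\mu$. With probability at least $0.99$, we have $|r-1|\le\varepsilon$ at all times.

*Proof.* Let $F$ be the product of the Kraus operators and unitaries along a history, and let $P=(R\otimes I)^{(i)}$. The matrices $G,M_j,J_j$ have zero row and column at $*$. Hence $F$ commutes with $P$, and $FP=PF'$ for an operator $F'$ acting only on the other sites. It follows that
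$$
F^\dagger(R\otimes A)^{(i)}F=(R\otimes A)^{(i)}F'^\dagger F' .
$$
In the initial product state, this has expectation $(\mu/\ell)\langle F'^\dagger F'\rangle$. That is $\mu$ times the value obtained for $A=I$. Summing over $i$ and normalizing proves the first claim.

The operator $X=(\overline{R\otimes I}-I)^2$ commutes with every operation of the protocol. So $\langle X\rangle$ is a nonnegative martingale. Its initial value is $N^{-2}\operatorname{Var}(\mathrm{Bin}(n,1/\ell))\le1/N$. Also $(r-1)^2\le\langle X\rangle$. By the maximal inequality for nonnegative martingales, the second claim fails with probability at most $1/(N\varepsilon^2)\le0.01$. ∎

**Lemma 7.** If $v\le200$ and $|r-1|\le\varepsilon$, then $|\langle\overline{G\otimes A}\rangle-\mu|\le3\varepsilon+Z$.

*Proof.* By (1), $G=R+(T-R)+\sum_jM_j$. The first term contributes $r\mu$, which is within $\varepsilon$ of $\mu$. By Lemma 3(4),
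$$
\pm(T-R)\otimes A\preceq(\varepsilon/200)\,V\otimes I,
$$
so the second term contributes at most $\varepsilon$ in absolute value. The remaining terms contribute at most $\sum_j|x_j|\le\varepsilon+Z$. ∎

### 5.2 Repairs pay for their own detection

**Lemma 8.** After repair test $(j,s)$, including its conditional unitary, the new potential $v'$ satisfies
$$
\mathbb E\,v'\le v-\frac\eta2(sx_j-\delta)_++\frac\nu m .
$$

*Proof.* Put $B=sM_j\otimes A$, and let $q=\langle p(\overline B)\rangle$ be the firing probability. All brackets in this proof refer to the state before the test.

*The measurement.* Apply Lemma 4 to $W=(V_j+2^{j+4}I)\otimes I$. By Lemma 3(5),
$$
2^{j+3}I\preceq W\preceq3\cdot2^{j+3}I,
$$
so $|B|_W\le5\sqrt3<9$. The hypothesis $9\lambda_1/N\le1/10$ holds by (4). The operator $V\otimes I-W$ commutes with $B$, so its contribution to the expected potential does not change. The measurement therefore increases the expected potential by at most
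$$
16(9\lambda_1/N)^2\,\|\overline W\|\,q\ \le\ C\,2^j\ell\,(\lambda_1/N)^2\,q\ \le\ 2^j\eta\,\frac\delta4\,q .
$$
The last inequality uses $N\ge C_0\ell\lambda_1/\delta$ and $\eta\delta=\delta^2/(60\ell)$.

*The unitary.* Put $X=sJ_j\otimes A$, which is anti-Hermitian. Lemma 3(2) gives $[V\otimes I,X]=-2^jB$. Also $\|[B,X]\|\le30$. By Taylor's theorem,
$$
e^{-\eta X}(V\otimes I)e^{\eta X}\preceq V\otimes I-2^j\eta B+15\cdot2^j\eta^2I .
$$
Sum over the sites and use $15\eta\ell=\delta/4$. The conditional unitary changes the expected potential by at most
$$
-2^j\eta\,\big\langle p(\overline B)(\overline B-\delta/4)\big\rangle .
$$

*The total.* Adding the two contributions,
$$
\mathbb E\,v'-v\le-2^j\eta\,\big\langle p(\overline B)(\overline B-\delta/2)\big\rangle .
$$
We have $p(x)\ge1/2$ for $x\ge\delta$. Together with (3) for $a=\delta/2$, this gives
$$
p(x)(x-\delta/2)\ge\tfrac12(x-\delta)_+-e^{-\Lambda}\qquad\text{for all }x .
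$$
By Jensen's inequality, $\langle(\overline B-\delta)_+\rangle\ge(sx_j-\delta)_+$. Finally, $2^j\ge1$ and $2^j\eta e^{-\Lambda}\le\nu/m$. ∎

### 5.3 The total excess is small

An *operation* is either a step or a call to Read. A subscript $t$ denotes a value after $t$ operations, and $\mathcal F_t$ is the history at that time. Let $I_t=1$ if operation $t+1$ is a step, and $I_t=0$ otherwise. Then $\mathbb E\sum_tI_t=m/\nu$.

If $I_t=1$, then $Z_t$ is computed with the query of that next step. If $I_t=0$, set $Z_t=0$. Note that every Read and every test is followed by a step for the same query.

Let $k_t$ be the number of guess updates so far, and let $i_t$ be the number of calls to Read. Let $\tau$ be the first time at which the protocol has finished, or at which one of the following holds:
$$
v_t>200,\qquad|r_t-1|>\varepsilon,\qquad k_t=K. \tag{5}
$$
This stopping time is used only in the analysis. It is at least $1$ and almost surely finite. Lemma 7 applies at all times $t<\tau$.

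**Lemma 9.** We have $\Pr[v_\tau>200]\le0.02$ and $\mathbb E\sum_{t<\tau}Z_t\le2000\,\ell^3/\varepsilon$.

*Proof.* Put $\gamma=16(40\lambda_0/N)^2$. Apply Lemma 4 with $W=V\otimes I$, using Lemma 3(3). It shows that a guess test satisfies
$$
\mathbb E\big[(1-\gamma\mathbf 1_{\rm fire})\,v'\big]\le v. \tag{6}
$$
Define $w_t=(1-\gamma)^{k_t}(1+\gamma_0)^{-i_t}$. By (4), we have $\gamma K\le1/4$, and in Version I also $\gamma_0m\le1/4$. In Version II, $i_t=0$. Thus $1/2\le w_t\le1$ for $t\le\tau$.

In a step, each repair test is chosen with probability at least $1/(4L)$. Also $\sum_{j,s}(sx_j-\delta)_+=Z$. Lemma 5, Lemma 8 and (6) therefore give, for $t<\tau$,
$$
\mathbb E[w_{t+1}v_{t+1}\mid\mathcal F_t]\le w_tv_t-\frac\eta{16L}Z_t+\frac\nu mI_t .
$$
Sum up to time $\min(\tau,t)$ and let $t\to\infty$. Fatou's lemma and monotone convergence give
$$
\frac12\,\mathbb E\,v_\tau+\frac\eta{16L}\,\mathbb E\sum_{t<\tau}Z_t\ \le\ 1+\frac\nu m\,\mathbb E\sum_tI_t\ =\ 2 .
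$$
The first claim follows from Markov's inequality. The second follows from $\eta=\varepsilon/(60\ell^2)$. ∎

### 5.4 There are few guess updates

**Lemma 10.** $\Pr[k_\tau=K]\le0.01$.

*Proof.* Suppose operation $t$ is a guess test that fires. Let $s$ be its sign and $g$ the guess before the update. Define
$$
a_t=\Big(sg+9\varepsilon-s\big\langle\overline{G\otimes A}\big\rangle_t\Big)_+ .
$$
For all other operations, put $a_t=0$.

Consider a guess test with $B=sG\otimes A$ and $\theta=sg+10\varepsilon$. By Jensen's inequality in the state after firing, the expectation of $a_t$ is at most $\langle p(\overline B)(\theta-\varepsilon-\overline B)_+\rangle_{t-1}$. By (3), this is at most $e^{-\Lambda}\le\nu/m$. Hence $\mathbb E\sum_ta_t\le1$.

If operation $t<\tau$ makes an update, then Lemma 7, applied at time $t$, gives
$$
s(\mu-g)\ge6\varepsilon-(Z_t+a_t). \tag{7}
$$
For each version we now define a quantity $\Phi\ge0$, initially at most $D/\varepsilon$. We show that each such update changes it by
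$$
\Delta\Phi\le-\varepsilon+2(Z_t+a_t). \tag{8}
$$

*Version I.* Initially $\Phi=0$. Afterwards, $\Phi=(|g-\mu|-4\varepsilon)_+$ for the query of the most recent Read. Clipping cannot increase $\Phi$. If $Z_t+a_t\le\varepsilon$, then (7) gives $s(\mu-g)\ge5\varepsilon$, so the update decreases $\Phi$ by $\varepsilon$. Otherwise, $\Delta\Phi\le\varepsilon\le-\varepsilon+2(Z_t+a_t)$. This proves (8).

A Read completed at time $t<\tau$ leaves $|g-\mu|\le4\varepsilon+Z_t$, by Lemmas 5 and 7. So it increases $\Phi$ by at most $Z_t$.

*Version II.* Put $\Phi=\varepsilon^{-1}\operatorname{Tr}\rho(\ln\rho-\ln\sigma)$. This is nonnegative, and initially at most $\varepsilon^{-1}\ln d$. The Golden–Thompson inequality states that $\operatorname{Tr}e^{X+Y}\le\operatorname{Tr}(e^Xe^Y)$ for Hermitian $X,Y$. Together with $e^{s\varepsilon A}\preceq I+s\varepsilon A+\varepsilon^2I$, it gives
$$
\varepsilon\,\Delta\Phi\le-s\varepsilon\mu+\ln\operatorname{Tr}(\sigma e^{s\varepsilon A})\le-s\varepsilon(\mu-g)+\varepsilon^2 .
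$$
Now (7) implies (8).

In both versions, sum the changes of $\Phi$ over the operations $t<\tau$. Since $\Phi\ge0$,
$$
\varepsilon\,k_{\tau-1}\le\frac D\varepsilon+2\sum_{t<\tau}(Z_t+a_t).
$$
By Lemma 9, $\mathbb E\,k_{\tau-1}\le(D+4001\ell^3)/\varepsilon^2\le(K-1)/100$. If $k_\tau=K$, then $k_{\tau-1}=K-1$. Markov's inequality completes the proof. ∎

### 5.5 The answers are correct

Call a time $t<\tau$ *bad* if $I_t=1$ and the current guess satisfies $|g-\mu|>15\varepsilon$.

**Lemma 11.** The expected number of bad times is at most $200\,\ell^2K/\varepsilon$.

*Proof.* By Lemma 9, the expected number of times $t<\tau$ with $Z_t>\varepsilon$ is at most $2000\ell^3/\varepsilon^2\le K$.

At any other bad time, Lemma 7 gives $|\langle\overline{G\otimes A}\rangle-g|>11\varepsilon$. So one of the two guess tests has $\langle\overline B\rangle-\theta\ge\varepsilon$. Since $\overline B-\theta I\preceq19\ell I$, we have $p(x)\ge(x-\theta)/(38\ell)$ on the spectrum of $\overline B$. Thus this test, if chosen, fires with probability at least $\varepsilon/(38\ell)$.

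The test is chosen with probability at least $1/(4\ell)$. So the next step makes an update with conditional probability at least $\varepsilon/(152\ell^2)$. There are at most $K$ updates up to time $\tau$. Hence the expected number of these bad times is at most $152\ell^2K/\varepsilon$. ∎

**Proof of Theorems 1 and 2.** By Lemmas 6, 9 and 10, the probability that one of the conditions (5) holds at time $\tau$ is at most $0.04$. If none holds, the protocol finishes at time $\tau$. In that case, an answer with error more than $15\varepsilon$ can only be output by a step that starts at a bad time.

Each step outputs with conditional probability $\nu$. By Lemma 11, the probability of an output at a bad time is at most $\nu\cdot200\ell^2K/\varepsilon=0.01$. Thus all answers have error at most $15\varepsilon$ with probability at least $0.95$.

It remains to count copies. We have $\ell=O(\log(1/\varepsilon))$ and $\Lambda=O(\log(m(D+1)/\varepsilon))$. By (4),
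$$
n=\ell N=O\Big(\frac{\ell\Lambda(\sqrt D+\ell^3)}{\varepsilon^2}+\mathbf 1_{\text{Version I}}\,\frac{\ell\sqrt m}\varepsilon\Big).
$$

In Version I, the first term is $O(\ell^4\log(m/\varepsilon)/\varepsilon^2)$. If $m\le\varepsilon^{-8}$, this is $O(\ell^5/\varepsilon^2)$. Otherwise,
$$
\ell^3\log(m/\varepsilon)/\varepsilon=O(m^{1/8}\log^4m)=O(\sqrt m),
$$
so the first term is absorbed by the second. This proves Theorem 1.

If $\ln d\le m$, Version II has $\Lambda=O(\log(m/\varepsilon))$, which gives the bound of Theorem 2. If $\ln d>m$, that bound follows from Theorem 1. ∎
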